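# A sextic lower bound for the Hilbert number

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every integer $k\ge2$ we construct a real planar polynomial vector field of degree at most $340k$ with at least $k^6$ nested hyperbolic limit cycles around its only equilibrium. Thus the Hilbert number $H(n)$ grows at least like $n^6$. The best previous lower bound had order $n^4$.

## 1. Introduction

The second part of Hilbert's sixteenth problem asks how many limit cycles a real planar polynomial vector field of degree at most $n$ can have. Let $H(n)$ be the supremum of these numbers. Smale [Sm] asked whether $H(n)\le n^q$ for a universal constant $q$. The known lower bounds have the following orders of growth.

| Order | Source |
|---|---|
| $n^2$ | Otrokov [Ot] |
| $n^2\log n$ | Christopher–Lloyd [CL]; better constants in [IS], [HL] |
| $n^2\log^2 n$ | Qin–Sun [QS] |
| $n^{2.221004}$ | Liu–Qin–Sun [LQS] |
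| $n^4$ | the preprint [Qu] |

The last of these gives a field of degree at most $12m$ with $m^4$ nested hyperbolic limit cycles around its only equilibrium. We raise the exponent from four to six, with the same configuration.

**Theorem.** *For every integer $k\ge2$ there is a real planar polynomial vector field of degree at most $340k$ that has exactly one equilibrium and at least $k^6$ nested hyperbolic limit cycles surrounding it. In particular,*
$$H(n)\ge\lfloor n/340\rfloor^6\qquad(n\ge680).$$

Hence any admissible exponent in Smale's question is at least $6$. The theorem does not decide whether such an exponent exists. The improvement is asymptotic, and we have not optimized the constant. The proof uses only standard facts about ordinary differential equations, Rouché's theorem and Sard's theorem.

### The idea

Our construction resembles the local-to-global scheme by which Lerario and Stecconi [LS] construct real singularities with rich topology:

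1. Choose a stable local model.
2. Make it appear, after rescaling, in many disjoint regions of a single polynomial.
3. Add up the local contributions, and conclude by transversality.

In [LS] the model is fixed and the polynomial is random, so each local event has positive probability. Here the model grows with the degree. We use a degenerating polynomial, for which all the local events occur at once.

Our model is the quadratic $z^2-\beta z+1$. As $\beta$ runs through $(-2,2)$, the sum of the $K$-th powers of its roots changes sign $K$ times. We place $N$ copies of this model, at different scales of $t$ and over different intervals of $h$, in one polynomial $Q(t,h)$ of degree $4N$ in $t$.

We arrange that the top $2N+1$ coefficients of $Q$ do not depend on $h$. For $K=2N^2$, the $K$-th power sum of all the roots is then a polynomial in $h$ of degree less than $N$. Subtracting the $K$-th powers of the positive roots exposes the oscillating complex pair. This gives about $2N^3$ sign changes from an expression with $O(N)$ terms (Section 2).

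Sections 3 and 4 transfer these signs to the period map of a rational differential equation on a cylinder. That equation has degree $O(N)$ in the angle and bounded degree in the other variable. Section 5 folds it into a planar field of degree $O(\sqrt N)$.

### Sources of ideas

The polynomial $Q$ is a one-variable instance of Viro's patchworking [Vi]. Using a trace to relate few powers of very high degree is analogous to the root-of-unity identities in Waring's problem for polynomials [NS]. Exponentiating a first variation, by conjugating an auxiliary flow with a member of the family, is a device also used in [LQS]. The folding is a trigonometric Kronecker substitution. We have not compared our proof with that of [Qu].

## 2. Few powers with many sign changes

Fix an integer $N\ge2$, and put
$$K=2N^2,\qquad \lambda=2N.$$
Define
$$\beta_j(h)=\begin{cases}h+2\lambda j,&1\le j\le N,\\ 2\lambda,&N<j\le 2N.\end{cases}$$
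For a large parameter $R\ge\lambda^5$, let
$$Q(t,h)=\sum_{j=0}^{2N}R^{-j(j+1)}t^{2j}-\sum_{j=1}^{2N}R^{-j^2}\beta_j(h)\,t^{2j-1}.$$
This polynomial has degree $4N$ in $t$ and degree $1$ in $h$.

We will track signs only on the finite set $S$ of sample points
$$h_{j,l}=-2\lambda j+2\cos(\pi l/K),\qquad 1\le j\le N,\quad 1\le l\le K-1.$$
The $N(K-2)$ open intervals $(h_{j,l+1},h_{j,l})$, with $1\le l\le K-2$, are pairwise disjoint.

Put $\alpha_{2i-1}=R^i\lambda^{-2}$ and $\alpha_{2i}=R^i\lambda$ for $1\le i\le 2N$. Define the *windows*
$$W_w=(\alpha_w,\lambda\alpha_w),\qquad 1\le w\le4N.$$
Since $R\ge\lambda^5$, we have
$$\alpha_{w+1}\ge\lambda^2\alpha_w.\tag{1}$$

Let $p(h)$ be the sum of the $K$-th powers of all $4N$ complex roots of $Q(\cdot,h)$.

**Lemma 1.** *The function $p$ is a real polynomial of degree less than $N$. If $R$ is large enough, the following hold for every $h=h_{j,l}\in S$.*

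*(a) Every positive root of $Q(\cdot,h)$ is simple and lies in a window. Each $W_w$ contains at most one root. When this root exists we call it $b_w(h)$, and $\partial_tQ$ has sign $(-1)^w$ there.*

*(b) The number*
$$E(h)=p(h)-\sum_{w:\ b_w(h)\text{ exists}}b_w(h)^K$$
*is nonzero and has sign $(-1)^l$.*

*Proof.* Only the coefficients of $t,t^3,\dots,t^{2N-1}$ depend on $h$. So the elementary symmetric function $e_\nu$ of the roots is constant for $\nu\le 2N$, and is affine in $h$ for every $\nu$. The $K$-th power sum is a weighted homogeneous polynomial of weight $K$ in the $e_\nu$, where $e_\nu$ has weight $\nu$. Therefore
$$\deg p\le \frac{K}{2N+1}<N.$$

For $1\le i\le2N$, direct substitution gives
$$R^{-i(i-1)}Q(R^iz,h)=\sum_{\nu=0}^{2N}R^{-(\nu-i)(\nu-i+1)}z^{2\nu}-\sum_{\nu=1}^{2N}R^{-(\nu-i)^2}\beta_\nu(h)z^{2\nu-1}.$$
As $R\to\infty$, the right side converges coefficientwise to
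$$z^{2i-2}\bigl(z^2-\beta_i(h)z+1\bigr).\tag{2}$$
Let $h=h_{j,l}$. The two roots of the quadratic factor are as follows.

- If $i<j$, then $\beta_i(h)<-2$. The roots are distinct and negative.
- If $i=j$, the roots are the nonreal numbers $\exp(\pm\sqrt{-1}\,\pi l/K)$.
- If $i>j$, then $\lambda+1<\beta_i(h)<\lambda^2$. The larger root lies in $(\beta_i-1,\beta_i)\subset(\lambda,\lambda^2)$. The smaller root is its reciprocal, so it lies in $(\lambda^{-2},\lambda^{-1})$. The derivative of (2) is negative at the smaller root and positive at the larger.

By Rouché's theorem, each such root $z$ gives a simple root $R^i(z+o(1))$ of $Q(\cdot,h)$. This root is real when $z$ is real, by uniqueness and complex conjugation. We obtain $4N$ distinct roots in this way, so there are no others. This proves (a).

The number $E(h)$ is the sum of the $K$-th powers of the roots that are not positive real numbers. These are the roots with $i\le j$. Hence
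$$E(h_{j,l})=2R^{jK}\bigl((-1)^l+o(1)\bigr)+O\bigl(R^{(j-1)K}\bigr).$$
Since $S$ is finite and does not depend on $R$, (b) follows. ∎

We fix such an $R$ from now on.

## 3. Reading the roots with a differential equation

For an equation $dx/dt=F(t,x)$ on $[t_0,t_1]\times\mathbb R$, write $X_\tau(x)$ for the value at time $\tau$ of the solution that equals $x$ at time $t_0$. An *exponential sum of length $q$* along this equation is a function
$$M(x)=\sum_{i=1}^q c_i\,\frac{\exp\bigl(\Lambda_iX_{\tau_i}(x)\bigr)}{X_{\tau_i}'(x)},\qquad c_i,\Lambda_i\in\mathbb R,\quad \tau_i\in[t_0,t_1].\tag{3}$$
The prime denotes the derivative in $x$.

**Proposition 2.** *There exist $0<t_0<t_1$, a constant $C_0>0$ and real polynomials $F_1(t,x)$, $F_2(t,x)$ with the following properties.*

*(a) $F_2>0$ for $t>0$, and*
$$\deg_tF_1\le32N,\quad \deg_tF_2\le32N+1,\quad \deg_xF_1\le9,\quad\deg_xF_2\le8.$$

*(b) The solutions of $dx/dt=F_1/F_2$ with initial values $x_{j,l}=C_0h_{j,l}$ exist on $[t_0,t_1]$.*

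*(c) Some exponential sum $M$ of length $5N$ along this equation satisfies $(-1)^lM(x_{j,l})>0$ for all $j,l$.*

*Proof.* A solution will receive a small displacement when it crosses the curve $Q=0$. A slow background contraction makes this displacement record the logarithm of the crossing time. A dilated copy of the curve then removes the displacement before the next window is reached.

**Step 1: the equation.** Put
$$\mu=\lambda^2\alpha_{4N}/\alpha_1,\qquad t_0=\alpha_1,\qquad t_1=\mu\lambda^2\alpha_{4N},$$
$$(\lambda_1,\lambda_2,\lambda_3,\lambda_4)=(1,\lambda,\mu,\mu\lambda),\qquad (s_1,s_2,s_3,s_4)=(1,-1,-1,1).$$
By (1), the open intervals $\lambda_aW_w$ are pairwise disjoint subsets of $(t_0,t_1)$. From left to right they are
$$W_1,\ \lambda W_1,\ \dots,\ W_{4N},\ \lambda W_{4N},\quad \mu W_1,\ \mu\lambda W_1,\ \dots,\ \mu W_{4N},\ \mu\lambda W_{4N}.\tag{4}$$

Let $Q_a(t,x)=Q(t/\lambda_a,x)$. For positive parameters $\kappa,\sigma,\varepsilon$, which will be fixed in this order, set
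$$F(t,x)=-\frac{\kappa x}{t}+\varepsilon f(t,x),$$
where
$$f=\frac1\pi\sum_{a=1}^4s_a\lambda_a^{-\kappa}\,\frac{\sigma\,(t\,\partial_tQ_a-\kappa x\,\partial_xQ_a)}{t\,(Q_a^2+\sigma^2)}.$$
Then $F_2=t\prod_a(Q_a^2+\sigma^2)$ and $F_1=FF_2$ satisfy (a).

In the coordinate $u=t^\kappa x$, the equation becomes
$$\frac{du}{dt}=\varepsilon\, t^\kappa f(t,ut^{-\kappa}).$$
Let $u(t,h)$ be its solution with $u(t_0,h)=h$, and put $C_0=t_0^{-\kappa}$. For fixed $\kappa,\sigma$ and small $\varepsilon$, this solution exists on $[t_0,t_1]$ for all $h$ near $S$. This gives (b). Smooth dependence on parameters also gives
$$u(\tau,h)=h+\varepsilon L(\tau,h)+O(\varepsilon^2),\qquad \partial_hu(\tau,h)=1+O(\varepsilon),\tag{5}$$
where
$$L(\tau,h)=\frac1\pi\sum_{a=1}^4s_a\int_{t_0}^{\tau}\Bigl(\frac t{\lambda_a}\Bigr)^{\kappa}\frac{d}{dt}\left[\arctan\frac{Q_a(t,ht^{-\kappa})}{\sigma}\right]dt.\tag{6}$$

**Step 2: the first variation records logarithms of roots.** Define
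$$\tau_w=\begin{cases}\lambda\alpha_w,&w\text{ even},\\ \mu\lambda\alpha_w,&w\text{ odd}.\end{cases}$$
For even $w$ this is the common endpoint of $W_w$ and $\lambda W_w$. For odd $w$ it is the common endpoint of $\mu W_w$ and $\mu\lambda W_w$. We claim that, for $h\in S$ and small $\kappa$,
$$\lim_{\sigma\to0^+}L(\tau_w,h)=\begin{cases}1+\kappa\log b_w(h)+O(\kappa^2),&\text{if }b_w(h)\text{ exists},\\ O(\kappa^2),&\text{otherwise.}\end{cases}\tag{7}$$

By Lemma 1(a), the zeros of $t\mapsto Q_a(t,h)$ in $[t_0,t_1]$ are the points $\lambda_ab_v(h)\in\lambda_aW_v$. They are simple, and the derivative there has sign $(-1)^v$. For small $\kappa$, the zeros of $t\mapsto Q_a(t,ht^{-\kappa})$ in $[t_0,t_1]$ are therefore of the form $\lambda_ab_v(h)+O(\kappa)$. They lie in the same open intervals and have the same derivative signs.

Integrate (6) by parts. As $\sigma\to0^+$, the function $\pi^{-1}\arctan(y/\sigma)$ converges boundedly to $\frac12\operatorname{sgn}y$. So the limit of $L(\tau_w,h)$ is a sum over the zeros $t<\tau_w$, in which the zero in $\lambda_aW_v$ contributes
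$$s_a(-1)^v(t/\lambda_a)^\kappa=s_a(-1)^v\bigl(1+\kappa\log b_v(h)\bigr)+O(\kappa^2).$$
The contributions of $W_v$ and $\lambda W_v$ cancel up to $O(\kappa^2)$. So do those of $\mu W_v$ and $\mu\lambda W_v$.

By (4), exactly one interval to the left of $\tau_w$ is unpaired. It is $W_w$ if $w$ is even and $\mu W_w$ if $w$ is odd. In both cases its sign $s_a(-1)^w$ is $+1$. This proves (7).

It follows that
$$\lim_{\kappa\to0^+}\ \lim_{\sigma\to0^+}\ \exp\Bigl(\frac K\kappa\bigl(L(\tau_w,h)-1\bigr)\Bigr)=\begin{cases}b_w(h)^K,&\text{if }b_w(h)\text{ exists},\\0,&\text{otherwise.}\end{cases}\tag{8}$$

**Step 3: the exponential sum.** Since $\deg p<N$, for $\gamma>0$ we can write
$$p\Bigl(\frac{e^{\gamma h}-1}{\gamma}\Bigr)=\sum_{\nu=0}^{N-1}d_\nu e^{\nu\gamma h}$$
with real $d_\nu$. The left side tends to $p(h)$ as $\gamma\to0$. By (8) and Lemma 1(b), we can fix $\gamma$, then $\kappa$, then $\sigma$, so that
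$$\widehat E(h)=\sum_{\nu=0}^{N-1}d_\nu e^{\nu\gamma h}-\sum_{w=1}^{4N}\exp\Bigl(\frac K\kappa\bigl(L(\tau_w,h)-1\bigr)\Bigr)$$
satisfies $(-1)^l\widehat E(h_{j,l})>0$ for all $j,l$.

Now put $\Lambda=K/(\kappa\varepsilon)$, and define $M$ by
$$M(C_0h)=\sum_{\nu=0}^{N-1}d_\nu e^{(\Lambda+\nu\gamma)h}-e^{-K/\kappa}\sum_{w=1}^{4N}\frac{e^{\Lambda u(\tau_w,h)}}{\partial_hu(\tau_w,h)}.$$
Since $u(\tau,h)=\tau^\kappa X_\tau(C_0h)$, this has the form (3) with $q=5N$. The first $N$ terms use the time $t_0$.

By (5),
$$\Lambda\bigl(u(\tau_w,h)-h\bigr)=\frac K\kappa L(\tau_w,h)+O(\varepsilon).$$
Hence $e^{-\Lambda h}M(C_0h)\to\widehat E(h)$ on $S$ as $\varepsilon\to0$. Any sufficiently small $\varepsilon>0$ gives (c). ∎

## 4. From exponential sums to periodic solutions

We now show that each term of (3) can be realized at a bounded cost in degree, however large $\Lambda_i$ is.

**Lemma 3.** *Let $\Lambda\in\mathbb R$ and let $I$ be a compact interval. The function $e^{\Lambda x}$ is a uniform limit on $I$ of functions $C/\varphi'(x)$, where $C>0$ and $\varphi$ is the time-one map, defined near $I$, of a polynomial vector field on $\mathbb R$ of degree at most $3$.*

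*Proof.* For $\Lambda=0$, use the zero field. Otherwise let
$$Z(y)=y^2(1-y),\qquad \chi(y)=y^3e^{-1/y}\qquad(0<y<1).$$
Write $y_T$ for the image of $y$ under the time-$T$ flow of $Z$. A computation gives $(\log(\chi/Z))'=1/Z$. Hence
$$\frac{\chi(y_T)}{Z(y_T)}=e^T\,\frac{\chi(y)}{Z(y)}.$$

For small $\eta>0$, the affine map $y=\eta+\eta^2\Lambda x$ sends $I$ into $(0,1)$. Let $\varphi$ be the time-one map of the cubic field $TZ$, written in the coordinate $x$. Then $\varphi'(x)=Z(y_T)/Z(y)$. With $C=e^{-T-1}/\chi(\eta)$ we get
$$\frac{C}{\varphi'(x)}=\frac{e^{-1}}{\chi(y_T)}\cdot\frac{\chi(y)}{\chi(\eta)}=\frac{e^{-1}}{\chi(y_T)}\,(1+\eta\Lambda x)^3\exp\frac{\Lambda x}{1+\eta\Lambda x}.$$
For fixed $\eta$, we have $y_T\to1$ uniformly on $I$ as $T\to\infty$, so the first factor tends to $1$. Now let $\eta\to0$. ∎

By a *cylinder polynomial* we mean a polynomial in $x$ whose coefficients are real trigonometric polynomials in $\theta$. A $2\pi$-periodic solution of a periodic scalar equation is *hyperbolic* if the period map has derivative different from $1$ at its initial value.

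**Proposition 4.** *For every $N\ge2$ there are cylinder polynomials $A$ and $B$, of trigonometric degree at most $47N+1$, with*
$$\deg_xA\le11,\qquad\deg_xB\le8,\qquad B>0\text{ everywhere},$$
*such that $dx/d\theta=A/B$ has at least $2N^3-2N$ hyperbolic $2\pi$-periodic solutions.*

*Proof.* Take $F$, $M$ and the points $x_{j,l}$ from Proposition 2, with $q=5N$. We say that a function *has the right signs* if its product with $(-1)^l$ is positive at every $x_{j,l}$. This is a finite set of strict inequalities, so it survives any sufficiently good pointwise approximation. In particular, after moving the times slightly and relabeling, we may assume that
$$t_0<\tau_1<\dots<\tau_q<t_1.$$

**Step 1: an equation with jumps.** Apply Lemma 3 to each $\Lambda_i$, on an interval containing all the points $X_{\tau_i}(x_{j,l})$. We obtain fields $V_i$ of degree at most $3$, their time-one maps $\varphi_i$, and constants $C_i>0$, such that
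$$\widetilde M(x)=\sum_{i=1}^q\frac{c_iC_i}{\varphi_i'(X_{\tau_i}(x))\,X_{\tau_i}'(x)}$$
has the right signs.

Put $t(\theta)=t_0+\frac12(t_1-t_0)(1-\cos\theta)$ and consider
$$\frac{dx}{d\theta}=G(\theta,x):=t'(\theta)F(t(\theta),x).\tag{9}$$
Its solutions are $\theta\mapsto X_{t(\theta)}(x)$. So its period map is exactly the identity near every $x_{j,l}$.

At the moment $\theta\in(0,\pi)$ when $t(\theta)=\tau_i$, insert the jump
$$g_i(x)=\varphi_i^{-1}\bigl(\varphi_i(x)+\delta c_iC_i\bigr)=x+\delta\,\frac{c_iC_i}{\varphi_i'(x)}+O(\delta^2).$$
Near the points $x_{j,l}$, the period map with these jumps is
$$\bigl(X_{\tau_q}^{-1}\circ g_q\circ X_{\tau_q}\bigr)\circ\dots\circ\bigl(X_{\tau_1}^{-1}\circ g_1\circ X_{\tau_1}\bigr)(x)=x+\delta\widetilde M(x)+O(\delta^2).$$
Fix $\delta>0$ so small that the displacement, meaning the period map minus the identity, has the right signs.

Each $g_i$ is the composition of the time-one maps of three fields: first $V_i$, then the constant field $\delta c_iC_i$, then $-V_i$. Apply these three maps at distinct but sufficiently close moments. By continuity, the displacement still has the right signs.

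We now have moments $0<\theta_1<\dots<\theta_{15N}<\pi$. The jump at $\theta_\nu$ is the time-one map of a polynomial field $U_\nu$ of degree at most $3$.

**Step 2: smoothing the jumps.** For $0<\omega<1$, let
$$P_\omega(\theta)=\frac{1-\omega^2}{2\pi(1-2\omega\cos\theta+\omega^2)}$$
be the Poisson kernel. Consider
$$\frac{dx}{d\theta}=G(\theta,x)+\sum_{\nu=1}^{15N}P_\omega(\theta-\theta_\nu)\,U_\nu(x).\tag{10}$$
We claim that, for $\omega$ near $1$, the solution starting at $x_{j,l}$ exists on $[0,2\pi]$. We also claim that its final value tends, as $\omega\to1$, to that of the solution with jumps.

Fix a small $\zeta>0$, and let $J_\nu=[\theta_\nu-\zeta,\theta_\nu+\zeta]$. Outside these intervals, the sum in (10) tends to zero locally uniformly as $\omega\to1$. So there the solutions of (10) converge to solutions of (9).

On $J_\nu$, let $\Phi^s$ be the flow of $U_\nu$, and substitute
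$$x=\Phi^{s(\theta)}(y),\qquad s(\theta)=\int_{\theta_\nu-\zeta}^{\theta}P_\omega(\psi-\theta_\nu)\,d\psi\in[0,1].$$
Let $y_*$ be the value of the solution with jumps just before $\theta_\nu$. The flow $\Phi^s(y)$ is defined for $0\le s\le1$ and $y$ in a fixed compact neighborhood of $y_*$. The substitution removes the $\nu$-th term of the sum. On that neighborhood, $|dy/d\theta|$ is then bounded by a constant independent of small $\zeta$ and of $\omega$ near $1$.

Thus $y$ changes by $O(\zeta)$ across $J_\nu$, while $s(\theta_\nu+\zeta)\to1$ as $\omega\to1$. By induction over $\nu$, the solution exists on $[0,2\pi]$, and the upper limit of its final error as $\omega\to1$ is $O(\zeta)$. Since $\zeta$ is arbitrary, both claims follow.

Fix $\omega$ so that the displacement of (10) has the right signs.

**Step 3: hyperbolicity.** Add a constant $c$ to the right side of (10), and let $\Delta(x,c)$ be the resulting displacement. For small $|c|$, it is still defined at all $x_{j,l}$ and has the right signs.

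The equation is smooth on the whole cylinder. So every solution starting between the smallest and largest $x_{j,l}$ is trapped between two solutions that exist on $[0,2\pi]$. Hence $\Delta(\cdot,c)$ is defined on that whole interval. By the intermediate value theorem, it has at least
$$N(K-2)=2N^3-2N$$
distinct zeros in the interior.

The variational equation gives $\partial_c\Delta>0$, so $\{\Delta=0\}$ is a smooth curve. Apply Sard's theorem to its projection onto the $c$-axis. For almost every small $c$, all zeros of $\Delta(\cdot,c)$ in the interior of the interval are simple. Fix such a $c$. The corresponding periodic solutions are hyperbolic.

**Step 4: degrees.** A positive common denominator for the right side is
$$B=F_2(t(\theta),x)\prod_{\nu=1}^{15N}\bigl(1-2\omega\cos(\theta-\theta_\nu)+\omega^2\bigr).$$
By Proposition 2(a), both $B$ and the corresponding numerator $A$ have trigonometric degree at most $(32N+1)+15N=47N+1$. Also $\deg_xB\le8$ and $\deg_xA\le\max(9,8+3)=11$. ∎

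## 5. Folding the cylinder into the plane

**Proposition 5.** *Let $m\ge1$ be an integer. Let $A,B$ be cylinder polynomials of trigonometric degree at most $m^2$, with $\deg_xA\le11$, $\deg_xB\le8$ and $B>0$. Suppose that $dx/d\theta=A/B$ has at least $Z$ hyperbolic $2\pi$-periodic solutions, where $Z$ is finite.*

*Then some real planar polynomial vector field of degree at most $46m+35$ has the origin as its only equilibrium, and has at least $Z$ nested hyperbolic limit cycles around it.*

*Proof.* Every real trigonometric polynomial of degree at most $(j+1)m$ can be written as
$$\sum_{i=0}^{j}T_i(\theta)\cos^i(m\theta),$$
where the $T_i$ are real trigonometric polynomials of degree at most $m$. This follows by induction on $j$ from the identity
$$\cos\nu\theta=2\cos(m\theta)\cos((\nu-m)\theta)-\cos((\nu-2m)\theta)$$
and its analogue for $\sin\nu\theta$. Therefore
$$A(\theta,x)=\sum_{i=0}^{m-1}\sum_{\nu=0}^{11}A_{i\nu}(\theta)\cos^i(m\theta)\,x^\nu,\qquad\deg A_{i\nu}\le m.$$
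There is a similar expression for $B$, with $\nu\le8$.

Use polar coordinates $(y_1,y_2)=(r\cos\vartheta,r\sin\vartheta)$ in the plane, and put $\rho=r^2$ and $\theta=2\vartheta$. For $\eta>0$ define
$$\widetilde A=\sum_{i,\nu}A_{i\nu}(\theta)\,(\rho-2)^i\left(\frac{\rho-2-\cos m\theta}{\eta}\right)^{\nu}.$$
Define $\widetilde B$ in the same way. Their degrees are bounded as follows.

| | Trigonometric degree in $\theta$ | Degree in $\rho$ |
|---|---|---|
| $\widetilde A$ | $12m$ | $m+10$ |
| $\widetilde B$ | $9m$ | $m+7$ |

Put
$$\mathcal A=\rho^{21m}\Bigl(\eta\widetilde A\widetilde B-m\sin(m\theta)\,(\widetilde B^2+\eta)\Bigr),\qquad \mathcal B=\rho^{21m+1}(\widetilde B^2+\eta).$$
With $z=y_1+\sqrt{-1}\,y_2$, we have
$$\rho^{D}e^{\sqrt{-1}\,\nu\theta}=z^{D+\nu}\,\bar z^{\,D-\nu}\qquad(|\nu|\le D).$$
Taking $D=21m$ shows that $\mathcal A$ and $\mathcal B$ are real polynomials in $y_1,y_2$. Their degrees are at most $42m+2(2m+17)=46m+34$. So the field
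$$\dot y_1=\mathcal Ay_1-\mathcal By_2,\qquad \dot y_2=\mathcal Ay_2+\mathcal By_1\tag{11}$$
has degree at most $46m+35$. Away from the origin it satisfies $\dot\vartheta=\mathcal B>0$. Hence the origin is its only equilibrium.

Along orbits of (11) we have $d\rho/d\theta=\rho\mathcal A/\mathcal B$. In the coordinate $x=(\rho-2-\cos m\theta)/\eta$, this reads
$$\frac{dx}{d\theta}=\frac{\widetilde A\widetilde B}{\widetilde B^2+\eta}.\tag{12}$$
In the same coordinate,
$$\widetilde A=\sum_{i,\nu}A_{i\nu}(\theta)(\cos m\theta+\eta x)^ix^\nu,$$
and similarly for $\widetilde B$. Since $B>0$, the right side of (12) converges to $A/B$ as $\eta\to0$, in $C^1$ on compact subsets of the cylinder.

For small $\eta$, the $Z$ given solutions therefore persist as distinct hyperbolic $2\pi$-periodic solutions $x_\eta(\theta)$ of (12). They are bounded uniformly in $\eta$. Each gives a closed orbit of (11),
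$$r^2=2+\cos(2m\vartheta)+\eta\,x_\eta(2\vartheta)>0.$$
These orbits are disjoint polar graphs, so they are nested around the origin. One turn in the plane covers two periods of (12). The multiplier of each orbit is therefore the square of a positive number different from $1$, and the orbit is a hyperbolic limit cycle. ∎

**Proof of the Theorem.** Let $k\ge2$, and take $N=k^2$ and $m=7k$. Then $47N+1\le m^2$, so Proposition 5 applies to the equation of Proposition 4. The resulting field has degree at most
$$46\cdot7k+35\le340k.$$
It has at least $2k^6-2k^2\ge k^6$ nested hyperbolic limit cycles around its only equilibrium. The bound on $H(n)$ follows by taking $k=\lfloor n/340\rfloor$. ∎
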